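# The inhomogeneous Gaussian free field in the five-vertex model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the height fluctuations of the five-vertex model, with boxed-plane-partition boundary conditions on a square lattice, converge to a Gaussian free field whose stiffness varies from point to point. This confirms, for this domain, a prediction of Kenyon and Prause. The interaction is not assumed to be small.

## 1. Introduction

### The model

Consider $n$ vertex-disjoint up-right paths on the $(N+n)\times(N+n)$ lattice. They enter at the bottom of the first $n$ columns and leave at the top of the last $n$. These are the boundary conditions of Burenev and Pronko [BP21], and configurations correspond to plane partitions in an $N\times N\times n$ box.

With homogeneous weights, a configuration has probability proportional to $r^{\#\text{corners}}$, where $r^2=w_5w_6/(w_3w_4)$. The model is free-fermionic only at $r=1$. The height $h(X,Y)$ is the number of paths passing northwest of the face with lower-left vertex $(X,Y)$.

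### Previous results

For this model there are determinant formulas [BP21, GKWZ], free energy asymptotics [BP24, CMP], boundary correlation functions [Bd], and the limit shape [GKW, KP]. Kenyon and Prause [KP, §1] predict that the fluctuations form an *inhomogeneous* Gaussian free field (GFF). Its stiffness $\kappa$ should be the square root of the Hessian determinant of the surface tension. The same prediction was made for the six-vertex model in [GBDJ].

The known GFF theorems have constant stiffness.

* Around curved limit shapes they cover dimer models [K08, BF, Pe], recently on general polygons [Hu], and Macdonald-type deformations [Ah].
* For interacting vertex and dimer models they concern flat limit shapes: weakly interacting dimers [GMT], and the six-vertex model in the plane [DKLM] and in domains [ADHLM].

Recent work on the domain-wall six-vertex model treats the limit shape and the edge [DW]. To my knowledge, the prediction has not been proved for any vertex model that is not a change of coordinates of a dimer model.

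### The theorem

Let $N\to\infty$ with $n/N\to\nu\in(0,\infty)$, and assume
$$\frac{\nu}{2+\nu}<r<\frac{2+\nu}{\nu},\qquad r\ne1. \tag{1.1}$$
This is the whole interval between the two phase transitions found in [BP24], with the free-fermion point removed. For the cubic box it is $1/3<r<3$.

By (1.1) there is $z_0=e^{i\theta_0}$, $0<\theta_0<\pi$, with $|r+z_0|=(1+r)/(1+\nu)$. Let $\Sigma$ be the genus-zero curve $R^2=(z-z_0)(z-\bar z_0)$. Cut it along $\Lambda=\{e^{i\theta}:|\theta|\le\theta_0\}$, and let sheet 1 be the sheet where $R\sim z$ at infinity.

Fix a coordinate $\zeta$ on $\Sigma$ that maps $\{\operatorname{Im}z>0\}$ onto the upper half-plane $\mathbb H$. Let $\zeta_0$ lie over $z_0$, and put $\Omega=\mathbb H\setminus\{\zeta_0\}$. Define
$$a=\frac{rz}{1+rz},\qquad b=\frac{z}{r+z},\qquad y=\frac12\Big[1+\nu-a-b+\frac{(1+\nu)(z+1)R}{(z+r)(z+1/r)}\Big],$$
$$S_0=\int y\,\frac{dz}{z},\qquad \vartheta=1+\frac1\pi\arg\frac{1+rz}{1+z/r}\in(0,2),$$
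with $\operatorname{Im}S_0=0$ on the negative axis of sheet 1.

The curved part of the limit shape is the envelope of the planes
$$\pi\vartheta\,\mathfrak h=X\arg(1+rz)+Y\arg\frac{1+z/r}{z}+\nu\big(\pi-\arg(1+z/r)\big)+\operatorname{Im}S_0,\qquad \zeta\in\mathbb H. \tag{1.2}$$
The proof recovers this description, which is of the type found in [GKW, KP]. The envelope is the graph of a function $\mathfrak h$ on an open set $\mathcal L$, and $\zeta:\mathcal L\to\mathbb H$ is a diffeomorphism. Let $p_0$ be the point where $\zeta=\zeta_0$. By symmetry it is the centre of the square.

Let $\Phi$ be the GFF on $\mathbb H$ with covariance
$$g(\zeta,\zeta')=-\frac1{2\pi^2}\log\Big|\frac{\zeta-\zeta'}{\zeta-\bar\zeta'}\Big|.$$
We write $\xi^\circ=\xi-\mathbb E\xi$.

**Theorem 1.** Assume (1.1).

**(a)** For every $f\in C_c^\infty(\mathcal L\setminus\{p_0\})$, in distribution,
$$\frac1{N^2}\sum_{X,Y}f\Big(\frac XN,\frac YN\Big)h^\circ(X,Y)\ \longrightarrow\ \int_{\mathcal L} f(p)\,\frac{\Phi(\zeta(p))}{\vartheta(\zeta(p))}\,dp .$$

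**(b)** If $(X,Y)/N\to p\in\mathcal L\setminus\{p_0\}$, then $h(X,Y)/N\to\mathfrak h(p)$, the variable $h(X,Y)$ is asymptotically normal, and
$$\operatorname{Var}h(X,Y)\sim\frac{\log N}{2\pi^2\vartheta(\zeta(p))^2}.$$

Since $\vartheta$ is harmonic, $\int\vartheta^2|\nabla u|^2=\int|\nabla(\vartheta u)|^2$ for compactly supported $u$. So $\Phi/\vartheta$ is the Gaussian field with action $\frac12\int\kappa|\nabla u|^2$ and $\kappa=\pi\vartheta^2$. Our $\pi\vartheta$ is the function $\theta$ of [KP], so this is the predicted field.

The point $p_0$ is excluded because our saddle-point estimates degenerate there. A point has zero capacity, so the allowed test functions still determine the limit field. Non-square lattices and parameters outside (1.1) are not treated.

### Method

We couple the model with a family of determinantal lozenge tilings, one for each monotone staircase across the base of the box (§2). Each tiling converges to a GFF (§§3–7). It also records the five-vertex fluctuations along its own staircase (§8).

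This says nothing about points that lie on no common staircase, and recovering their correlations is the main difficulty. We prove that in a tiling, the mean height conditioned on the *exact discrete* configuration outside a disc is harmonic up to $o(1)$ (§6). Neighbouring staircases share most of their tilings. Unique continuation then carries the field from one staircase to the next (§9).

**Conventions.** Put $L=\log N$. We write $A\lesssim B$ for $A\le L^CB$. "With overwhelming probability" means with probability $1-O(N^{-j})$ for every $j$. At finite $N$, the objects above are computed with $n/N$ in place of $\nu$. All estimates are locally uniform in this ratio.

## 2. A coupling with lozenge tilings

Delete the forced vertical steps at the ends of each path, and translate the $s$-th path from the left by $-(s,n+1-s)$. This gives $n$ weakly ordered paths across $[0,N]^2$. Let $\Pi(m,k)$ count those passing above the cell $[m-1,m]\times[k,k+1]$, with $\Pi(0,k)=\Pi(m,N)=0$. Then
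$$h(X,Y)\ge s\iff\Pi(m,k)\ge s,\qquad m=X+1-s,\quad k=Y-n-1+s. \tag{2.1}$$

There are two corners per horizontal run. Every path starts a run in column 1. The number of runs starting in column $m\ge2$ at height $k+1$ is
$$\omega(m,k)=\Pi(m,k)-\max\{\Pi(m-1,k),\Pi(m,k+1)\}.$$
So $\Pi$ has weight $\prod c_m^{\omega(m,k)}$, where $c_1=1$ and $c_m=r^2$ for $m\geq2$.

A *staircase* $\gamma$ is an up-right lattice path from $(0,0)$ to $(N,N)$. Its *past* is the set of points weakly northwest of it. Order staircases by inclusion of pasts, and let $\gamma_-$ and $\gamma_+$ be the smallest and largest.

Let $T_\gamma$ be the random sequence of interlacing partitions
$$\emptyset=\lambda^0\prec\lambda^1\prec\dots\prec\lambda^{2N}=(n^N)$$
with weight $\prod_t q_t^{|\lambda^t|-|\lambda^{t-1}|}$. Here $q_t=c_m$ on the $m$-th horizontal step of $\gamma$, and $q_t=1$ on vertical steps.

**Proposition 2.** There are random partitions $\lambda^{(m,k)}$, $0\le m,k\le N$, with the following properties.

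1. Along each staircase $\gamma$ they have the law of $T_\gamma$.
2. The array $\Pi(m,k)=\lambda^{(m,k)}_{k+1}$ has the five-vertex law.
3. Let $U_\gamma=(\lambda_j^{(m,k)}:(m,k)\in\gamma,\ j\le k+1)$. Given $\Pi|_\gamma$, the array $U_\gamma$ is independent of the restriction of $\Pi$ to the past of $\gamma$.

The construction uses Bender–Knuth toggles, as in the local description of the RSK correspondence. Related links between corner weights and Schur measures appear in [Ye, GP].

*Proof.* Sample $T_{\gamma_-}$. Given $\lambda^-=\lambda^{(m,k)}$, $\lambda=\lambda^{(m,k+1)}$ and $\lambda^+=\lambda^{(m+1,k+1)}$, define $\lambda'=\lambda^{(m+1,k)}$ by
$$\lambda'_j=A_j+B_j-\lambda_j,\qquad A_j=\max(\lambda^-_j,\lambda^+_{j+1}),\quad B_j=\min(\lambda^-_{j-1},\lambda^+_j),$$
where $B_1=\lambda_1^+$. This reflects $\lambda_j$ in its allowed interval $[A_j,B_j]$. We have
$$A_j+B_{j+1}=\lambda^-_j+\lambda^+_{j+1}. \tag{2.2}$$
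Hence $|\lambda|+|\lambda'|=|\lambda^-|+|\lambda^+|$, so the reflection exchanges the two step weights. This proves 1.

Let $\mathcal P_\gamma$ be the set of pairs consisting of a monotone array $\Pi$ on the past of $\gamma$ and an array $U_\gamma$. We require that they agree on $\gamma$, have the prescribed boundary values, and satisfy all interlacing inequalities among the entries of $U_\gamma$. Give such a pair the weight
$$\prod_{\text{past}}c_m^{\omega(m,k)}\prod_{(m-1,k)\to(m,k)\text{ in }\gamma}c_m^{\sum_{j\le k}(\lambda_j^{(m,k)}-\lambda_j^{(m-1,k)})}. \tag{2.3}$$

Flip one corner of $\gamma$ as above. The reflections with $j\le k+1$ use only entries of $U_\gamma$. The constraints on $\lambda_{k+2}=\Pi(m,k+1)$ are monotonicity constraints on $\Pi$. So the flip is a bijection $\mathcal P_\gamma\to\mathcal P_{\gamma'}$.

It preserves (2.3), because $\omega(m+1,k)=\lambda'_{k+1}-A_{k+1}$ and (2.2) gives
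$$\omega(m+1,k)+\sum_{j\le k}(\lambda'_j-\lambda^-_j)=\sum_{j\le k+1}(\lambda_j^+-\lambda_j).$$
For $\gamma_-$, (2.3) is the weight of $T_{\gamma_-}$. So (2.3) gives the law on every $\mathcal P_\gamma$, and its product form gives 3.

For $\gamma_+$, interlacing forces $\lambda_j^{(N,k)}=n$ for $j\le k$, and (2.3) is the five-vertex weight. This gives 2. ∎

The points $\lambda^{\mathsf T}_i+n-i$, $1\le i\le n$, where $\lambda^{\mathsf T}$ is the conjugate partition, turn $T_\gamma$ into $n$ non-intersecting paths with steps $0$ or $1$. Equivalently, $T_\gamma$ is a lozenge tiling of a hexagon. Divide all $q_t$ by $r$, which does not change the law. Then $N-1$ steps have weight $r$ and $N+1$ have weight $1/r$.

On each time slice, the unoccupied sites (*holes*) are at $n-1+j-\lambda_j$. Let $H(m,k,x)$ count the holes in $[0,x)$, and let $\ell$ be the position of the $(k+1)$-st hole. Then
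$$\Pi(m,k)=n+k-\ell,\qquad h(X,Y)\ge s\iff H(m,k,Y)>k, \tag{2.4}$$
with $m,k$ as in (2.1). The array $U_\gamma$ determines $\min(H,k+1)$ along $\gamma$.

From now on, staircases have a bounded number of corners and converge after rescaling by $N$.

## 3. The spectral curve

In this section lengths are divided by $N$. For $p=(m,k,x)\in[0,1]^2\times\mathbb R$ put $\tau=m+k$ and
$$S(\zeta;p)=S_0+m\log(1+rz)+k\log(1+z/r)-x\log z,\qquad D=z\partial_zS=y+ma+kb-x.$$

Let $y_1,y_2$ be the values of $y$ on the two sheets. By the choice of $z_0$, the function $y_1$ has no poles, $y_1(0)=0$ and $y_1(\infty)=\nu$. Also $y_1+y_2=1+\nu-a-b$. On the outer side of the unit circle,
$$y_1-y_2=\frac{2(1+\nu)\cos(\theta/2)\sqrt{2\cos\theta-2\cos\theta_0}}{2\cos\theta+r+1/r}. \tag{3.1}$$
This is positive for $|\theta|<\theta_0$ and positive imaginary for $\theta_0<\theta<\pi$.

Let $s_i$ and $v_i$ be the values of $\operatorname{Re}S_0$ and $\operatorname{Re}S$ on sheet $i$. Normalize them by
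$$s_1+s_2=-\log|(1+rz)(1+z/r)z^{-1-\nu}|.$$
By (3.1), $\phi(\theta)=(s_1-s_2)(e^{i\theta})$ vanishes on $[0,\theta_0]$ and strictly decreases on $[\theta_0,\pi]$. On the unit circle,
$$v_{1,2}=\pm\tfrac12\phi+(\tau-1)\log|1+re^{i\theta}|+\text{const}. \tag{3.2}$$

Call $p$ *liquid* if $D$ has a zero in $\mathbb H$.

**Lemma 3.**

1. This zero $\zeta(p)$ is unique and simple.
2. The points with a given $\zeta$ form a segment, called a *characteristic*. Its projection to the $(m,k)$ square has negative slope and separates $(0,0)$ from $(1,1)$.
3. The liquid points over any staircase are mapped by $\zeta$ homeomorphically onto $\mathbb H$. The map is locally bi-Lipschitz, uniformly in the staircase.
4. The point $\zeta(p)$ lies on sheet 1, over $\Lambda$, or on sheet 2, according as $\tau<1$, $\tau=1$ or $\tau>1$.

*Proof.* The poles of $D$ are simple and lie over $-r$ and $-1/r$. Two poles on the same sheet have residues of the same sign, so there is a real zero between them. At most two zeros remain. This proves 1.

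The function $y$ is real on $\partial\mathbb H$, and its singular parts are those of $-a$ and $-b$. Hence $\operatorname{Im}y<0$ in $\mathbb H$. Applying this on both sheets gives
$$0<-\operatorname{Im}y<\operatorname{Im}a+\operatorname{Im}b.$$
The equation $\operatorname{Im}D=0$ reads $m\operatorname{Im}a+k\operatorname{Im}b=-\operatorname{Im}y$, and $\operatorname{Re}D=0$ then determines $x$. This gives 2 and the bijection in 3. Locally $|\Delta\zeta|\asymp|a\Delta m+b\Delta k-\Delta x|\asymp|\Delta p|$, because $\Delta m$ and $\Delta k$ have the same sign.

By (3.2), $\operatorname{Im}D$ vanishes at a point of $\mathbb H$ over $\Lambda$ exactly when $\tau=1$. In that case the zeros of $D$ are symmetric in the circle of $\Sigma$ lying over $\Lambda$, so by uniqueness $\zeta(p)$ lies on that circle. Thus, along a staircase, $\tau-1$ has constant sign on each sheet.

Let $\zeta$ tend nontangentially on sheet 1 to $-1/r$ if the staircase starts horizontally, and to $-r$ otherwise. Then $\tau\to0$, so the sign on sheet 1 is negative. Finally, exchanging the sheets and replacing $p$ by $(1-m,1-k,1+\nu-x)$ changes $D$ to $-D$. This proves 4. ∎

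## 4. The inverse Kasteleyn matrix

Fix a staircase and label sites by $p=(t,x)$, with $t=m+k$. When evaluating $S$ and $\zeta$ at a site, we use the rescaled numbers of steps of weight $r$ and $1/r$. Before rescaling, these differ from $m$ and $k$ by at most one.

Split each site into an in-vertex and an out-vertex. The paths become a dimer model whose edges are holes, flat steps and up steps, with Kasteleyn entries $K_e=1,-1,-q_t$. The increment of $H$ in the $x$ direction is the indicator of a hole. Its increment in the $t$ direction is the indicator of an up step.

Put
$$e_p(z)=z^{-x}\prod_{s\le t}(1+q_sz),\qquad W(z)=z^{-N-n}(1+rz)^{N-1}(1+z/r)^{N+1}.$$
Let $(\mathbf u,\mathbf c)$ be the columns of the Fokas–Its–Kitaev matrix of degree $n$ for the weight $W$ on the unit circle $\mathbb T$. Thus $\mathbf u$ is polynomial and $\det(\mathbf u,\mathbf c)=1$. The inner and outer parts of $\mathbf c$ satisfy $\mathbf c_+-\mathbf c_-=W\mathbf u$.

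The Eynard–Mehta formula, in the form of Duits and Kuijlaars [DK], gives the inverse Kasteleyn matrix between an out-vertex $p$ and an in-vertex $p'$:
$$G(p,p')=\frac{\mathbf 1_{t\ge t'}}{2\pi i}\oint\frac{e_p}{e_{p'}}\frac{dz}z-\frac1{(2\pi i)^2}\oint\!\!\oint\frac{\det(W(w)\mathbf u(w),\mathbf u(z))}{z-w}\,\frac{e_p(z)}{e_{p'}(w)}\,\frac{dz\,dw}z. \tag{4.1}$$

By (3.1), the equilibrium density is positive inside $\Lambda$ and vanishes like a square root at its ends. Off $\Lambda$ the variational inequality $\phi<0$ is strict. This is the regular one-cut case of the Deift–Zhou analysis [DKMVZ]. For this family of weights with $n=N$ it is carried out in [CDKL]. The extra factor $(1+z/r)/(1+rz)$ contributes only a nonvanishing Szegő function $\mathcal D$. We use the following standard conclusions.

**(R1)** After multiplication by a constant matrix of determinant one, $|\mathbf u|\le CN^{1/6}e^{Ns_1}$ and $|\mathbf c|\le CN^{1/6}e^{-Ns_1}$ everywhere.

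**(R2)** Locally uniformly for non-real $z,w\notin\Lambda$, with lifts $\zeta,\zeta'$ to sheet 1,
$$\frac{\det(\mathbf u(z),\mathbf c(w))}{z-w}=e^{N(S_0(\zeta)-S_0(\zeta'))}\frac{\mathcal D(\zeta)}{\mathcal D(\zeta')}\frac{\sqrt{(d\zeta/dz)(d\zeta'/dw)}}{\zeta-\zeta'}\big(1+O(1/N)\big).$$

**(R3)** These estimates persist when $\zeta,\zeta'$ are continued slightly across the interior of $\Lambda$ from the side $\pm$, provided $\mathbf c$ is replaced by $\mathbf c_\pm$ and $\mathbf u$ by $\mp\mathbf c_\mp/W$.

Here (R2) is the usual outer parametrix, rewritten using the fact that $\sqrt{(z-z_0)/(z-\bar z_0)}$ is a Möbius function of $\zeta$. Statement (R3) is the lens factorization.

Conjugate $K$ and $G$ by $\exp(N\operatorname{Re}S(\zeta(p);p))$, keeping the same names. Locally the edge weights stay bounded above and below. Write $\xi^+=\xi$ and $\xi^-=\bar\xi$.

**Proposition 4.** Each liquid point $p_*$ with $\zeta(p_*)\in\Omega$ has a macroscopic neighbourhood, called a *patch*, in which the following hold. Here $p,p'$ are sites over a common staircase, at lattice distance $d$.

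**(K1)** $|G(p,p')|\le C/(1+d)$.

**(K2)** For $d\ge\sqrt N$,
$$G(p,p')=\frac1N\sum_{\epsilon,\epsilon'=\pm}\frac{\alpha(p)^\epsilon\,\beta(p')^{\epsilon'}}{\zeta(p)^\epsilon-\zeta(p')^{\epsilon'}}+O(\sqrt N/d^2).$$
The functions $\alpha$ and $\beta$ are $e^{iN\operatorname{Im}S(\zeta(p);p)}$ and its inverse, each times a smooth nonvanishing function of $p/N$.

**(K3)** For $t=t'$ and $d\le\sqrt N$,
$$G(p,p')=\delta_{xx'}-\frac{\sin(d\arg z)}{\pi d}+O(N^{-1/2}).$$
An up step of weight $q$ has probability $\frac1\pi\arg(1+qz)+O(N^{-1/2})$.

**(K4)** Let $e=(p_e,p'_e)$ be the edge giving the increment of $H$ along a unit step, and let $d\zeta$ be the increment of $\zeta$ along that step. With a fixed sign,
$$K_e\alpha(p_e)\beta(p_e')=\pm\frac{N\,d\zeta}{2\pi i}+O(1/N).$$
The products $K_e\alpha(p_e)\overline{\beta(p'_e)}$ oscillate: their partial sums along lattice lines are bounded.

*Proof.* Let $z_*$ be the saddle point for $p_*$, and $v_*$ the value of $\operatorname{Re}S$ there. We first deform the contours in (4.1) so that the double integral is exponentially small unless both variables are near $\{z_*,\bar z_*\}$.

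*Case $\tau<1$.* The function $v_1$ is subharmonic off $\{0,\infty\}$. It has no local minimum in the open upper half-plane: it is harmonic off $\Lambda$, and by (3.2) it increases strictly with $\theta$ along $\Lambda$.

By the maximum principle, each of the two ascending sectors at $z_*$ connects within $\{v_1>v_*\}$ to a logarithmic pole at $0$ or $\infty$. The two sectors cannot connect to each other, since they would enclose a local minimum. So the upper half-plane contains a curve $\Gamma'$ from $0$ to $\infty$ through $z_*$, with $v_1>v_*$ away from $z_*$.

The descending sectors lie on opposite sides of $\Gamma'$. Both reach the real axis, again because there is no local minimum. Reflecting, we obtain a loop $\Gamma$ around $0$ on which $v_1<v_*$ away from $z_*,\bar z_*$.

Move $z$ to $\Gamma$. Let $O$ be the region bounded by $\Gamma'\cup\bar\Gamma'$ that contains the positive axis. On $\mathbb T\cap O$ write $W\mathbf u=\mathbf c_+-\mathbf c_-$, and apply Cauchy's theorem in $O\setminus\mathbb T$. This replaces that part of the $w$ integral by an integral of $\mathbf c$ over $\partial O$, plus a residue at $w=z$. The residue contributes
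$$\frac1{2\pi i}\int_{\bar z_*}^{z_*}\frac{e_p}{e_{p'}}\frac{dz}z \tag{4.2}$$
to the double integral, along an arc crossing the positive axis.

On $\mathbb T\setminus O$, the $w$ factor has exponential size $e^{-Nv_2}$. By (3.2), $v_2$ increases with $\theta\in[0,\pi]$. Also $v_2\ge v_1$ on $\mathbb T$, strictly off $\Lambda$. Comparing with the point of $\Gamma'\cap\mathbb T$ of least argument gives $v_2>v_*$ on $\mathbb T\setminus O$. So this part is exponentially small.

*Case $\tau>1$.* Exchange the roles of $z$ and $w$, using the symmetry at the end of Lemma 3.

*Case $\tau=1$.* Now $z_*=e^{i\theta_*}$ with $\theta_*<\theta_0$. On both lips of the cut, $\operatorname{Re}S=v_*$, and its radial derivative is the real function $D$. This function has the sign $\varepsilon$ of $D(\zeta_0)$, except on the arc $|\theta|\le\theta_*$ of the lip containing $\zeta(p_*)$.

For small $\eta>0$, put $z$ on the circle of radius $e^{-\varepsilon\eta}$ and $w$ on the circle of radius $e^{\varepsilon\eta}$. Fix $\theta_1\in(\theta_*,\theta_0)$. By (3.2) and (R1), both factors are exponentially small for $|\theta|\ge\theta_1$.

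For $|\theta|\le\theta_1$, split $\mathbf u=(\mathbf c_+-\mathbf c_-)/W$ in both variables. By (R3) there is one term for each lip, and the terms for the other lip are small. For the lip containing $\zeta(p_*)$, move the $z$ and $w$ arcs across $\mathbb T$ on $|\theta|<\theta_*$. They now cross at $z_*$ and $\bar z_*$, and the residue is (4.2) up to sign. The sign is $+$: for $p=p'$ the original double integral is a probability, and the new one is $O(N^{-1/2})$ by the estimate below.

*Local analysis.* The strict inequalities persist for $p,p'$ in a small patch. Near $z_*$, replace the contours by segments through $z(p)$ and $z(p')$, parallel to the steepest descent and ascent directions for $p_*$. They cross at one point $\xi$, which replaces $z_*$ in (4.2). On these segments the conjugated integrand is
$$O\Big(|z-w|^{-1}e^{-cN(|z-z(p)|^2+|w-z(p')|^2)}\Big),\qquad |z(p)-z(p')|\asymp d/N.$$
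So the double integral is $O(\min(N^{-1/2},1/d))$. For $d\ge\sqrt N$, Laplace's method and (R2) give the expression in (K2), with
$$\alpha(p)\beta(p)=\pm\frac1{2\pi i}\frac{d\zeta/dz}{z\,\partial_z^2S}=\pm\frac{\partial_x\zeta}{2\pi i},$$
where $\partial_x$ is taken in rescaled coordinates.

The single integrals combine into one integral over an arc of $|z|=|\xi|$. The arc crosses the negative axis if $t\ge t'$, and the positive axis otherwise. The modulus of the integrand is largest at the endpoints, where it is $O(e^{-cd^2/N})$. If $|t-t'|\ge c'd$, it decays from the endpoints at a rate proportional to $d$. Otherwise a radial deformation gives the same decay. So this term is $O(e^{-cd^2/N}/(1+d))$.

This proves (K1) and (K2). Evaluating the single integral gives (K3).

Differentiating $D=0$ gives $\partial_t\zeta=-\frac{qz}{1+qz}\partial_x\zeta$, which yields the first part of (K4). The second part follows by summation by parts, since the frequencies $2\arg z$ and $2\arg(1+qz)$ lie in $(0,2\pi)$. ∎

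## 5. Local moments and the limit surface

**Lemma 5.** In a patch, for each $j$:

1. $\|H^\circ(p)-H^\circ(p')\|_j\le C_j\log(2+|p-p'|)$.
2. There is $\eta>0$ with the following property. If $2j$ sites are at mutual distances at least $N^{1-\eta}$, then $\mathbb E\prod_{i\le j}(H^\circ(p_i)-H^\circ(p'_i))$ equals the corresponding moment of $\Phi$, up to $O(N^{-\eta})$.

*Proof.* We follow Kenyon's method [K01, K08]. Write the $i$-th increment as a sum along its own lattice path. For distinct edges,
$$\mathbb E\prod_i\mathbf 1_{e_i}^\circ=\prod_iK_{e_i}\cdot\det\big[\mathbf 1_{i\ne l}\,G(p_{e_i},p'_{e_l})\big].$$

For 1, choose $j$ paths that leave $p$ and $p'$ at distinct angles, as in [GMT]. If $d_i$ is the distance from $e_i$ to the nearer endpoint, then $|e_i-e_l|\ge c(d_i+d_l)-C$. By (K1), each term is $O(\prod_i(1+d_i)^{-1})$. Coincident edges have $d_i=O(1)$ and obey the same bound. Summing gives 1.

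For 2, choose paths at mutual distance at least $cN^{1-\eta}$, each made of boundedly many lattice segments. Insert (K2) and (K4). The errors and the oscillating terms contribute $O(N^{-1/2+C_j\eta})$. What remains is the integral of
$$\sum_{\epsilon}\det\Big[\frac{\mathbf 1_{i\ne l}}{\zeta_i^{\epsilon_i}-\zeta_l^{\epsilon_l}}\Big]\prod_i\Big(\frac{\pm d\zeta_i}{2\pi i}\Big)^{\epsilon_i}.$$
This determinant is the sum over pairings of $\prod(\zeta_i^{\epsilon_i}-\zeta_l^{\epsilon_l})^{-2}$ [K01]. The result is Wick's formula for $g$. ∎

Call a sequence of signed measures $\sigma_N$ on sites *admissible* if:

* their images under $\zeta$ lie in a fixed compact subset of $\Omega$ and converge weakly to some $\sigma$;
* every ball of radius $d\ge1$ has $|\sigma_N|$-mass at most $Cd/N$.

Write $H(\sigma_N)=\int H^\circ\,d\sigma_N$. A function $\psi\in C_c^\infty(\Omega)$ defines such a sequence, by rounding each $\zeta$ to a nearest site.

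By Lemma 5, admissible measures of total mass zero in one patch satisfy $H(\sigma_N)\to\Phi(\sigma)$, jointly in all moments. Indeed, the tuples not covered by part 2 have mass $O(N^{-\eta})$, and part 1 bounds their moments by $CL^j$.

In rescaled coordinates, put $\mathcal H(p)=x+\frac1\pi\operatorname{Im}S(\zeta(p);p)$. Since $\zeta(p)$ is a critical point,
$$\partial_m\mathcal H=\tfrac1\pi\arg(1+rz),\qquad\partial_k\mathcal H=\tfrac1\pi\arg(1+z/r),\qquad\partial_x\mathcal H=\rho:=1-\tfrac1\pi\arg z. \tag{5.1}$$

**Lemma 6.** At liquid points, $\mathbb EH/N\to\mathcal H$. On each characteristic, $\mathcal H-k$ is affine, negative at the northwest end and positive at the southeast end.

*Proof.* The gradients converge by (K3). In the limit $\tau\to0$ used in Lemma 3, we have $\mathcal H\to0$ and $0\le H\le t$. This fixes the additive constant.

The function $\mathcal H-k$ is affine for fixed $\zeta$ by its definition. At the northwest end, $m=0$ or $k=N$ in lattice units. Then $\lambda_{k+1}=0$, so all paths lie below the $(k+1)$-st hole. At the southeast end, $k=0$ or $m=N$, and the first $k$ holes lie below all paths. At a liquid point both paths and holes have positive density, which gives the strict inequalities. ∎

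Thus $\zeta\in\mathbb H$ smoothly parametrizes the surface $\mathcal S=\{\mathcal H=k\}$. Substituting
$$m=X-\mathfrak h,\qquad k=Y-\nu+\mathfrak h,\qquad x=Y$$
turns the equations $\mathcal H=k$ and $D=0$ into the envelope (1.2).

By (5.1), the projections of $\mathcal S$ to $(m,k)$ and to $(X,Y)$ are local diffeomorphisms, and
$$dX\,dY=(\vartheta/\rho)\,dm\,dk. \tag{5.2}$$
The first projection is injective because $H$ is monotone in $x$. Injectivity of the second is shown in §10.

## 6. Conditioning on the exterior of a disc

Let $\zeta_1$ lie in a compact subset of $\Omega$, and let $B$ be the set of vertices with $|\zeta-\zeta_1|\le1/L$. Condition on all edges not contained in $B$. The result is a dimer model on a random subgraph of $B$. Denote its expectation by $\mathbb E_B$ and its inverse Kasteleyn matrix by $G_B$.

**Proposition 7.** There is $c>0$ such that, with probability $1-O(N^{-10})$, the following hold on the disc $|\zeta-\zeta_1|\le c/L$.

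1. $|G_B-G|\le N^{-0.7}$.
2. $\mathbb E_BH-\mathbb EH$ is within $N^{-0.1}$ of a harmonic function of $\zeta$.

*Proof.* Put $Q=G_B-G$. Let $B_j$ be the concentric disc of radius $\varrho_j=100^{-j}/L$, and let $M_j=\max_{B_j\times B_j}|Q|$.

*Step 1: a polynomial bound.* Let $Z$ be the dimer partition function, and $Z_{pp'}$ the partition function with the vertices $p,p'$ deleted. Bounding a cofactor by a permanent and summing over exterior configurations gives
$$\mathbb E|G_B(p,p')|\le Z_{pp'}/Z$$
for $p,p'$ in the interior of $B$.

Let $e=(p,o')$ and $\tilde e=(o,p')$ be disjoint edges. Superimpose matchings counted by $Z_{pp'}$ and $Z_{oo'}$, and add $e$ and $\tilde e$. The result is a double-dimer configuration. It arises at most as often in this way as it does in the expansion of $Z^2$. Hence
$$|K_eK_{\tilde e}|\,Z_{pp'}Z_{oo'}\le Z^2.$$
Since $Z_{oo'}/Z\ge|G(o,o')|$, we get $\mathbb E|G_B(p,p')|\le C/|G(o,o')|$.

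Suppose $|p-p'|\ge N^{0.9}$. As $o$ runs over the neighbours of $p'$, the numbers $\alpha(o)$ span $\mathbb C$ over $\mathbb R$, uniformly. The same holds for $\beta(o')$. So (K2) gives $|G(o,o')|\ge c/N$ for some choice of $o,o'$, and $\mathbb E|G_B(p,p')|\le CN$.

By Markov's inequality and Lemma 5(1), the following hold with probability $1-O(N^{-10})$:

* $|Q(p,p')|\le N^{16}$ for all such pairs;
* every increment of $H$ within $B$ has conditional variance at most $N^{0.01}$.

The rest of the proof is deterministic on this event.

*Step 2: a Cauchy formula.* In the interior of $B$ we have $KQ=0$ and $QK=0$. Let $\chi$ and $\chi'$ be the indicators of the discs of radii $\varrho_j/2$ and $\varrho_j/3$. Then
$$\chi Q\chi'=G\,[K,\chi]\,Q\,[\chi',K]\,G.$$
Each commutator has $O(N)$ entries, supported along its circle. For $j=0$ this gives $M_1\lesssim N^{16}$.

For $j\geq1$, insert (K2) for both factors $G$. On the disc of radius $\varrho_j/4$ we obtain
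$$Q(p,p')=\sum_{\epsilon,\epsilon'}\alpha(p)^\epsilon\beta(p')^{\epsilon'}A_{\epsilon\epsilon'}(\zeta(p),\zeta(p'))+\text{error},\qquad|\text{error}|\lesssim M_jN^{-1/2}. \tag{6.1}$$
Here $A_{\epsilon\epsilon'}$ is holomorphic in $(\zeta^\epsilon,\zeta'^{\epsilon'})$, and $A_{-\epsilon,-\epsilon'}=\overline{A_{\epsilon\epsilon'}}$. These functions and their first derivatives are $\lesssim M_j$.

*Step 3: improving the bound.* We claim that there is an absolute $\delta>0$ such that, for fixed $j\geq 1$ and large $N$,
$$M_j\ge N^{-0.7}\quad\Longrightarrow\quad M_{j+1}<N^{-\delta}M_j. \tag{6.2}$$

Fix two discs $O_1,O_2$ of radius $\varrho_j/100$, centred at $\zeta_1\pm\varrho_j/20$. Near $\zeta\in O_1$ and near $\zeta'\in O_2$, take lattice segments of length $\lfloor N^{3/4}\rfloor$ that cross no corner of the staircase. The conditional covariance of the two height increments is
$$-\sum_{e,\tilde e}K_eK_{\tilde e}\,G_B(p_e,p'_{\tilde e})\,G_B(p_{\tilde e},p'_e).$$
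By Step 1 it has modulus at most $N^{0.01}$.

In this sum $|G|\lesssim1/N$. Insert (6.1), freeze $A$ along the segments, and use (K4). With
$$P_{\epsilon\epsilon'}=A_{\epsilon\epsilon'}(\zeta,\zeta')A_{\epsilon'\epsilon}(\zeta',\zeta),$$
we get
$$\Big|\sum_{\epsilon,\epsilon'}P_{\epsilon\epsilon'}\Big(\frac{\partial\zeta}{2\pi i}\Big)^\epsilon\Big(\frac{\partial'\zeta'}{2\pi i}\Big)^{\epsilon'}\Big|\lesssim N^{-1.49}+M_j^2N^{-1/4}+\frac{M_j}N\lesssim M_j^2N^{-0.09}.$$
Each of $\partial,\partial'$ can be $\partial_x$ or $\partial_t$. Since $\partial_x\zeta$ and $\partial_t\zeta$ are linearly independent over $\mathbb R$, the four choices give
$$|P_{\epsilon\epsilon'}|\lesssim M_j^2N^{-0.09}\quad\text{on }O_1\times O_2,\text{ for all }\epsilon,\epsilon'. \tag{6.3}$$

Suppose $M_{j+1}\ge N^{-\delta}M_j$. By (6.1), some $|A_{\epsilon\epsilon'}|$ is $\gtrsim N^{-\delta}M_j$ at a point of $B_{j+1}^2$. Since $|A_{\epsilon'\epsilon}|=|A_{\epsilon\epsilon'}|$, each of the two factors of $P_{\epsilon\epsilon'}$ is this large somewhere in $B_{j+1}^2$.

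For either factor $A$, the function $\log(|A|/L^CM_j)$ is nonpositive and subharmonic in each variable. Apply the sub-mean inequality on the bidisc of radius $\varrho_j/5$ around the point where $A$ is large. This bidisc contains $O_1\times O_2$. So the mean of the function over $O_1\times O_2$ is at least $-C_0\delta\log N$, with $C_0$ absolute.

Adding the bounds for the two factors contradicts (6.3) if $2C_0\delta<0.09$. This proves (6.2). Boundedly many iterations give part 1.

*Step 4: harmonicity.* Apply (6.1) with $M_j\le N^{-0.7}$. Along a unit step, $\mathbb E_BH-\mathbb EH$ changes by
$$K_eQ(p_e,p'_e)=\pm2\operatorname{Re}\Big[\frac{N}{2\pi i}A_{++}(\zeta,\zeta)\,d\zeta\Big]+\text{oscillating terms}+O(N^{-1.15}).$$
Sum along lattice segments. By summation by parts, the oscillating terms contribute $\lesssim N^{-0.7}$. The main term is the real part of the integral of a holomorphic function, up to an error $\lesssim N^{-0.7}$. This proves part 2. ∎

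Let $\varphi\in C_c^\infty(\Omega)$. Suppose $F_N$ is bounded in $L^2(\mathbb P)$ and is determined by the edges outside a fixed neighbourhood of $\operatorname{supp}\varphi$. Split $\varphi$ by a partition of unity at scale $c/L$, which costs only powers of $L$. Proposition 7 then gives
$$\mathbb E\big[F_N\,H(\Delta\varphi)\big]\to0. \tag{6.4}$$
Note that the heights outside a disc are determined by the edges outside it.

## 7. Each tiling converges to the GFF

**Proposition 8.** For every staircase and all admissible measures, $H(\sigma_N)\to\Phi(\sigma)$ jointly in distribution, with convergence of second moments.

*Proof. Step 1: mass zero.* An admissible measure of mass zero is a finite sum of such measures supported in patches. So all its moments are bounded, and we may pass to a subsequential limit field.

By (6.4), the $j$-point function of the gradient of this field is harmonic in each variable away from the diagonals. It is therefore real analytic on the connected set of distinct $j$-tuples in $\Omega$. It agrees with that of $\Phi$ when all points lie in one patch, and hence everywhere on this set.

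The diagonals contribute nothing. To see this, mollify at scale $\eta$. The tuples with two points within $C\eta$ of each other have mass $O(\eta)$. Increments of the mollified field have moments bounded by powers of $\log(1/\eta)$, since the field is Gaussian in each patch. Now let $\eta\to0$. We use this mollification argument again below.

*Step 2: the additive constant for $\gamma_-$.* At time $N+1$, the weights are constant on each side of the slice. So the path positions $x_i$ form an orthogonal polynomial ensemble [Jo]. Let $\mathbf v=(\phi_n,\phi_{n-1})^{\mathsf T}$ consist of its orthonormal functions, and let $a_n=O(N)$ be the recurrence coefficient.

Along a subsequence, the matrix measures $\frac{a_n}N\sum_x\mathbf v(x)\mathbf v(x)^{\mathsf T}\delta_{x/N}$ converge to a positive semidefinite measure $\mathsf M$. For $f\in C^1$, the Christoffel–Darboux formula gives
$$\operatorname{Var}\sum_if(x_i/N)\to\frac12\iint\Big(\frac{f(x)-f(x')}{x-x'}\Big)^2d\mu,\qquad \mu=\operatorname{tr}\big(\mathsf M(dx)\operatorname{adj}\mathsf M(dx')\big)\ge0. \tag{7.1}$$

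On this slice $x=y+b$. This function has two real poles and takes real values at non-real points, so it is a Joukowski map in a suitable coordinate on $\mathbb H$. Rescale the liquid interval to $(-1,1)$. The $g$-energy of $f'(x)\,dx$ is then the familiar GUE variance, namely (7.1) with $\mu$ replaced by
$$\mu_0=\frac{1-xx'}{2\pi^2\sqrt{(1-x^2)(1-x'^2)}}\,dx\,dx'.$$

Let $I$ be the liquid interval with the point $\zeta=\zeta_0$ removed. By Step 1, the two quadratic forms agree on $C_c^\infty(I)$. Polarizing with disjoint supports gives $\mu=\mu_0$ on $I^2$ off the diagonal. Positivity then forces $\mu$ to vanish on the diagonal of $I^2$ and on $I\times I^c$.

Since $2\det\mathsf M(I)=\mu(I^2)>0$, the matrix $\mathsf M(I)$ is positive definite. So $\mu(I\times I^c)=0$ implies $\mathsf M(I^c)=0$. Hence $\mu=\mu_0$.

The limiting variance therefore equals the $g$-energy also when $f'\in C_c^\infty(I)$ has integral one. Such an $f'$ can have arbitrarily small energy: spread it logarithmically near an endpoint. Subtracting a multiple of it reduces any admissible measure to mass zero, at arbitrarily small mean-square cost. This proves the proposition for $\gamma_-$.

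*Step 3: other staircases.* Any two ordered staircases can be joined by boundedly many flips of rectangles of diameter at most $\delta N$. Consecutive tilings share all slices outside a time interval of length $2\delta N$. By Lemma 3(3), the unshared part of a fixed disc in $\Omega$ has area $O(\delta)$. So for small $\delta$, consecutive fields coincide on an open subset of the disc.

Suppose the proposition holds for one staircase in the chain. For the next, second moments are bounded by Step 1. The limiting covariance equals $g$ on an open set, and by (6.4) it is harmonic in each variable off the diagonal. So it equals $g$. Subtracting a unit-mass test function of small energy again reduces the claim to Step 1. ∎

## 8. The position of a tagged hole

**Lemma 9.** Condition a tiling on the states of any set of edges. On any slice, $H(x)$ is distributed as a sum of independent Bernoulli variables. The third cumulants of $H(x)$ and $H(x+1)$ differ by at most an absolute constant.

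*Proof.* We claim that $\mathbb E\prod_{x\text{ a hole}}d_x\ne0$ whenever the $d_x$ are nonzero and $\sum_x|\arg(d_{x+1}/d_x)|<\pi$.

By the Lindström–Gessel–Viennot and Cauchy–Binet formulas, this expectation is a nonzero multiple of $\det(A\,\mathrm{diag}(d)^{-1}A'^{\mathsf T})$. Here $A$ and $A'$ have $n$ rows and nonnegative maximal minors. Conditioning is a limit of changes of edge weights. By Hurwitz's theorem we may therefore assume that all these minors are positive.

If the determinant vanishes, there is a complex $u\ne0$ in the row space of $A$ with $(u_x/d_x)\in\ker A'$. By the Gantmacher–Krein theorem [GK], nonzero real vectors in the row space have at most $n-1$ sign changes, and those in the kernel have at least $n$.

Apply this to the real parts of $e^{i\theta}u_x$ and $e^{i\theta}u_x/d_x$, and integrate over $\theta\in[0,\pi]$. The total turning angle of $(u_x)$ is at most $(n-1)\pi$, while that of $(u_x/d_x)$ is at least $n\pi$. This contradicts the assumption on $d$ and proves the claim.

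So $\mathbb Es^{H(x)}$ has only real nonpositive zeros, which is the first assertion. Next write
$$\mathbb E\big[s^{H(x)}s'^{\,H(x+1)-H(x)}\big]=\mathbb Es^{H(x)}\cdot\big(1+(s'-1)\varpi(s)\big).$$
By the claim this is nonzero for $|s-1|,|s'-1|<1/2$, so $|\varpi|\le2$ there. Put $s'=s$, take logarithms near $s=1$, and apply Cauchy's estimate. ∎

Uniformly for $\zeta$ in compact subsets of $\Omega$, we have
$$\operatorname{Var}H(x)=\frac L{2\pi^2}+O(\sqrt L). \tag{8.1}$$
To see this, let $H_\pm$ be the averages of $H$ over $x\pm[\delta N,2\delta N]$ on the slice. They have bounded variance by Proposition 8. The covariance of $H(x)-H_-$ and $H(x)-H_+$ is a weighted sum of $G(u,u')G(u',u)$ over $u<x\le u'$. For $d\le\delta N$, there are $d$ pairs at distance $d$, each of weight one. By (K2) and (K3), each pair contributes $1/(2\pi^2d^2)$, up to oscillating terms and errors whose total is $O(1)$. This gives (8.1).

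By Lemma 9 and (8.1), $H(x)$ satisfies Bernstein's inequality with variance $O(L)$.

Call $(m,k)$ *regular* if, after rescaling, it is the projection of a point of $\mathcal S$ whose $\zeta$ lies in a fixed compact subset of $\Omega$. On such a slice, let $x_0$ be the least integer with $\mathbb EH(x_0)\ge k$. By Lemma 6, $(m,k,x_0)/N$ approaches $\mathcal S$. Evaluate $\rho$ at this site and put
$$V=\ell-x_0+\frac{H(x_0)-k}\rho .$$
By (2.4),
$$\Pi^\circ(m,k)=H^\circ(x_0)/\rho-V^\circ. \tag{8.2}$$

**Lemma 10.** Fix $m$, and let $f_k$ be bounded coefficients supported on regular $(m,k)$. Then $\operatorname{Var}\big(\frac1N\sum_kf_kV_{m,k}\big)\to0$, uniformly in $m$.

*Proof.* Since $\{\ell\ge x\}=\{H(x)\le k\}$, (K3) and Bernstein's inequality give
$$\mathbb P(|\ell-x_0|>s)\le Ce^{-c\min(s,s^2/L)},\qquad s\le\sqrt N. \tag{8.3}$$
When $|\ell-x_0|\le L^2$, we have $\rho V=H^\circ(x_0)-H^\circ(\ell)+o(1)$. Taking the maximum over this window and using Lemma 5(1) with large $j$ gives
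$$\|V\|_4=O(L^\eta)\quad\text{for every }\eta>0. \tag{8.4}$$

Let $B$ be the disc of §6 centred at $(m,k,x_0)$. We show that
$$\Big\|\mathbb E_BV-\frac{1-\rho}{2\rho}\Big\|_2=O(L^{-0.01}). \tag{8.5}$$

Let $\tilde H$ be the average of $H$ over $x_0+[N/L^2,2N/L^2]$. By Lemma 5 and Proposition 8, $\operatorname{Var}\tilde H=O(\log L)$. So with probability $1-O(L^{-0.05})$, Proposition 7 applies and
$$\operatorname{Var}_B\tilde H\le L^{0.1},\qquad\mathbb E_B(H(x_0)-k)^2\le L^{1.05}.$$
Work on this event.

Conditional and unconditional covariances of holes at distance $d$ differ by $O(N^{-0.7}/(1+d)+N^{-1.4})$. Let $J$ be an increment of $H$ from $x_0$ over at most $N^{1/8}$ sites. Then conditioning changes $\operatorname{Var}J$ and $\operatorname{Cov}(J,H(x_0)-\tilde H)$ by $o(1)$. We use this twice.

First take $J=H(x_0)-H(x_0-\lfloor N^{1/8}\rfloor)$. By (K1) and (K3), $\operatorname{Var}J\le CL$ and $\operatorname{Cov}(J,H(x_0)-\tilde H)\ge cL$. By Cauchy–Schwarz,
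$$\operatorname{Var}_BH(x_0)\ge c'L.$$

Next take $J=H(x)-H(x_0)$ with $|x-x_0|\le L^{0.55}$. By Lemma 5(1) and (K1), both quantities are $O(\log^2L)$. Hence
$$\operatorname{Var}_BH(x)=\operatorname{Var}_BH(x_0)+O(L^{0.1}).$$
In this window we also have $\mathbb E_BH(x)=\mathbb E_BH(x_0)+\rho(x-x_0)+O(N^{-0.4})$. By Lemma 9, the third cumulant varies by $O(L^{0.55})$.

For a sum $\xi$ of independent Bernoulli variables with variance $\varsigma^2$ and third cumulant $\kappa_3$, the Edgeworth expansion [Vo] states that, uniformly,
$$\mathbb P(\xi\le k)=\mathcal N(u)+\frac{\kappa_3}{6\varsigma^3}(1-u^2)\mathcal N'(u)+O(\varsigma^{-2}),\qquad u=\frac{k+\frac12-\mathbb E\xi}\varsigma.$$
Here $\mathcal N$ is the normal distribution function. Apply this in the identity
$$\mathbb E_B\ell-x_0=\sum_{x>x_0}\mathbb P_B(H(x)\le k)-\sum_{x\le x_0}\mathbb P_B(H(x)>k).$$

By (8.3), the terms outside the window are negligible in mean square. Inside it, freezing $\varsigma$ and $\kappa_3$ at $x_0$ costs $O(L^{-0.9})$ per term. The midpoint rule and $\int(1-u^2)\mathcal N'(u)\,du=0$ then give
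$$\mathbb E_B\ell-x_0=\frac{k+\frac12-\mathbb E_BH(x_0)}\rho-\frac12+O(L^{-0.35}).$$
Using (8.4) on the exceptional event proves (8.5).

If $|k-k'|\ge CN/L$, then with overwhelming probability $V_{m,k'}$ is determined by heights outside $B$. By (8.4) and (8.5), its covariance with $V_{m,k}$ tends to zero uniformly. The remaining pairs form a fraction $O(1/L)$, and (8.4) controls them. ∎

## 9. Transport between staircases

For a staircase $\gamma$, let $\Omega_\gamma$ be the set of $\zeta\in\Omega$ whose point on $\mathcal S$ projects strictly southeast of $\gamma$. By Lemma 6, this is exactly the region of the tiling $T_\gamma$ where $\mathcal H<k$. It shrinks as $\gamma$ increases.

**Proposition 11.** Let $\gamma\le\gamma'$. Let $F_N$ be uniformly bounded functions of $\Pi$ restricted to the past of $\gamma$. In any joint subsequential limit $(F,\Phi_\gamma,\Phi_{\gamma'})$ of $F_N$ and the two tiling fields,
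$$\big(F,\Phi_\gamma|_{\Omega_{\gamma'}}\big)\overset{d}{=}\big(F,\Phi_{\gamma'}|_{\Omega_{\gamma'}}\big).$$

This is a form of the constancy of fluctuations along characteristics proposed for growth models in [BF].

*Proof.* Fix discs $O_1,\dots,O_j$ with disjoint closures in $\Omega_{\gamma'}$. Join $\gamma$ to $\gamma'$ by small flips, as in §7, so that consecutive fields coincide on an open subset of each $O_i$. Pass to a subsequence along which all these fields converge jointly with $F_N$.

Let $\tilde\gamma$ be any staircase in the chain. With overwhelming probability, $H<k$ on a neighbourhood of all the discs in $T_{\tilde\gamma}$. This has two consequences.

* The heights in the discs are functions of $U_{\tilde\gamma}$. By Proposition 2(3), in expectations against them we may replace $F_N$ by $\mathbb E[F_N\mid\Pi|_{\tilde\gamma}]$.
* On each slice, the $(k+1)$-st hole lies outside the discs. So $\Pi|_{\tilde\gamma}$ is determined by the heights outside them.

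We can therefore apply (6.4). For $\varphi\in C_c^\infty(O_1)$, $\psi_i\in C_c^\infty(O_i)$ and bounded continuous $\Theta$,
$$\mathbb E\big[F\,\Phi_{\tilde\gamma}(\Delta\varphi)\,\Theta(\Phi_{\tilde\gamma}(\psi_2),\dots,\Phi_{\tilde\gamma}(\psi_j))\big]=0.$$
Since $\Phi_{\tilde\gamma}$ is Gaussian, this extends to the case where $\Theta$ is the product of its arguments. Thus the distribution
$$\mathbb E\big[F\,\Phi_{\tilde\gamma}(\zeta_1)\cdots\Phi_{\tilde\gamma}(\zeta_j)\big]$$
is harmonic in each variable on $O_1\times\dots\times O_j$. In particular it is real analytic there.

For consecutive staircases these functions agree on an open subset, hence on the whole product. So they agree for $\gamma$ and $\gamma'$ at all distinct points of $\Omega_{\gamma'}$. By mollification, all the mixed moments agree.

The same applies to every bounded continuous function of $F$. The fields are Gaussian, so these mixed moments determine the joint law. ∎

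## 10. Proof of Theorem 1

**Part (b).** Take a point of $\mathcal S$ with $\zeta\in\Omega$ and coordinates $(p,\mathfrak h)$. By (2.4),
$$\mathbb P(h(X,Y)\ge s)=\mathbb P(H(m,k,Y)-k>0).$$
Raising $s$ by one replaces $(m,k)$ by $(m-1,k+1)$. By (K3), this changes $\mathbb E[H-k]$ by $-\vartheta+o(1)$. By Lemma 6, that mean crosses zero at some $s_0=N\mathfrak h+o(N)$.

By Lemma 9 and (8.1), $H$ is asymptotically normal with variance $\sim L/2\pi^2$, and it has Bernstein tails. Hence $\vartheta(h-s_0)/\sqrt{L/2\pi^2}$ converges to a standard normal variable, with all moments.

In particular $h/N\to\mathfrak h$. So $(X,Y)$ determines $\mathfrak h$, and therefore determines the point of $\mathcal S$. The projection of $\mathcal S$ to $(X,Y)$ is thus injective off $\zeta_0$. Being a local diffeomorphism, it is injective everywhere. This proves (b), and shows that $\zeta:\mathcal L\to\mathbb H$ is a diffeomorphism.

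**Part (a).** Using (2.1), write $h$ as a sum of indicators $\mathbf 1\{\Pi(m,k)\ge s\}$, and group the terms by $(m,k)$.

With overwhelming probability, $|h-N\mathfrak h|\le\delta N$ on the support of $f$. For small $\delta$, only regular $(m,k)$ then contribute random terms. For these, (8.3) gives $|\Pi-(n+k-x_0)|\le L^2$ with overwhelming probability.

Let $f_{m,k}$ be the value of $f$ at the face corresponding to $s=n+k-x_0$. Taylor expansion of $f$ gives
$$\frac1{N^2}\sum_{X,Y}f\,h^\circ=\frac1N\sum_mZ_m+o(1),\qquad Z_m=\frac1N\sum_kf_{m,k}\Pi^\circ(m,k), \tag{10.1}$$
where the error tends to zero in mean square.

Let $\gamma^m$ be the staircase $(0,0)\to(m,0)\to(m,N)\to(N,N)$, and suppose $m/N\to\mathsf m$. By (8.2) and Lemma 10, in the tiling $T_{\gamma^m}$ we have
$$Z_m=H(\sigma_N)+o(1)$$
in mean square. Here $\sigma_N$ gives mass $f_{m,k}/(N\rho)$ to the site $(m,k,x_0)$.

This sequence is admissible. Its limit $\sigma_{\mathsf m}$ is the image under $\zeta$ of the measure $(f/\rho)\,dk$ on the curve $\mathcal S\cap\{m=\mathsf m\}$. By Proposition 8 and compactness, the $Z_m$ have uniformly bounded variance.

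Fix $\mathsf m_1<\dots<\mathsf m_j$. Take a joint subsequential limit $Z^{(i)},\Phi_i$ of the column statistics and the tiling fields, and put $\Omega_i=\Omega_{\gamma^{m_i}}$. We claim that for each $i$,
$$\big(Z^{(1)},\dots,Z^{(i-1)},\Phi_i|_{\Omega_i}\big)\overset d=\big(\Phi(\sigma_{\mathsf m_1}),\dots,\Phi(\sigma_{\mathsf m_{i-1}}),\Phi|_{\Omega_i}\big).$$

For $i=1$ this is Proposition 8. Suppose it holds for $i$. The measure $\sigma_{\mathsf m_i}$ lies on smooth arcs of $\partial\Omega_i$, so it is a limit in $g$-energy of test functions supported in $\Omega_i$. We may therefore append $Z^{(i)}=\Phi_i(\sigma_{\mathsf m_i})$ on the left and $\Phi(\sigma_{\mathsf m_i})$ on the right.

Now restrict the fields to $\Omega_{i+1}$. The first $i$ column statistics depend only on the past of $\gamma^{m_i}$. So Proposition 11 lets us replace $\Phi_i$ by $\Phi_{i+1}$, which proves the claim for $i+1$.

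Thus the column statistics converge jointly to $(\Phi(\sigma_{\mathsf m_i}))_{i\le j}$.

Finally, sample $j$ columns independently and uniformly. Their average approximates $\frac1N\sum_mZ_m$ with mean-square error $O(1/j)$, uniformly in $N$. The same holds for the limit. So (10.1) converges in distribution to
$$\int_0^1\Phi(\sigma_{\mathsf m})\,d\mathsf m=\iint\frac f\rho\,\Phi(\zeta)\,dm\,dk=\iint\frac f\vartheta\,\Phi(\zeta)\,dX\,dY,$$
where the last step is (5.2). ∎
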